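\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\FF}{\mathbb{F}}\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}\newcommand{\Aff}{\mathbb{A}}
\newcommand{\x}{\bm{x}}\newcommand{\y}{\bm{y}}\newcommand{\z}{\bm{z}}
\newcommand{\cc}{\bm{c}}\newcommand{\uu}{\bm{u}}\newcommand{\bb}{\bm{b}}
\newcommand{\eps}{\epsilon}\newcommand{\grad}{\nabla}
\newcommand{\rad}{\operatorname{rad}}
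\newcommand{\Sn}{S^{\natural}}
\newcommand{\sumstar}{\sideset{}{^*}\sum}

\begin{document}

\title{Nonsingular cubic forms in six and seven variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Assuming the Riemann hypothesis for the Hasse--Weil $L$-functions of hyperplane sections, we prove the Hardy--Littlewood asymptotic, the Hasse principle and weak approximation for every nonsingular cubic form over $\QQ$ in seven variables.
In six variables we show that there are $O(B^{3+\eps})$ zeros of height at most $B$.
Under this hypothesis, Hooley's Hasse principle required eight variables, and the senary bound of Hooley and Heath-Brown required a diagonal form.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\ZZ[x_1,\dots,x_m]$ be a nonsingular cubic form, with zero locus $V\subseteq\PP^{m-1}$.
For $B\ge 2$ and $w\in C_c^\infty(\RR^m)$, put
\[
N_F(B)=\#\{\x\in\ZZ^m:|\x|\le B,\ F(\x)=0\},\qquad
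N_{F,w}(B)=\sum_{\x\in\ZZ^m:\,F(\x)=0}w(\x/B).
\]
Square-root cancellation in the circle method would give
\begin{equation}\label{HL}
N_{F,w}(B)=(\mathfrak{S}\,\sigma_\infty(w)+o(1))B^{m-3}\qquad(m\ge 7),
\end{equation}
where $\mathfrak{S}$ and $\sigma_\infty(w)$ are the singular series and singular integral.
At the barrier $m=6$ it would give $N_F(B)\ll B^{3+\eps}$.
The main results in this direction are the following.
\begin{itemize}
\item The Hasse principle holds for $m\ge 10$ by Heath-Brown \cite{HB83}, and for $m=9$ by Hooley \cite{Hoo88}.
\item It holds for $m=8$ under a Riemann hypothesis for Hasse--Weil $L$-functions, by Hooley \cite{Hoo14}. Browning and Vishe \cite{BV15} proved an unconditional analog over $\FF_q(t)$.
\item If $m=6$ and $F$ is \emph{diagonal}, then $N_F(B)\ll B^{3+\eps}$ under the same kind of hypothesis, by Hooley \cite{Hoo86,Hoo97} and Heath-Brown \cite{HB98}. Wang \cite[\S1]{Wan21} points out that parts of that argument had not been extended to general $F$.
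\end{itemize}
We reach the barrier for all nonsingular $F$, under that hypothesis.

From now on $m\in\{6,7,8\}$.
For $\cc\in\ZZ^m$ let $V_{\cc}$ be the scheme $F(\x)=\cc\cdot\x=0$, and let $\Delta(\cc)\in\ZZ[\cc]$ be its discriminant \cite[\S3]{Wan23}.
Thus $V_{\cc}$ is smooth of dimension $m-3$ over $\FF_p$ exactly when $p\nmid\Delta(\cc)$.
Write $\mathcal{S}_0$ for the set of $\cc\in\ZZ^m$ with $\Delta(\cc)=0$, and $\mathcal{S}_1$ for its complement.
For $p\nmid\Delta(\cc)$, let $p^{(m-3)/2}\alpha_{\cc,j}(p)$, $1\le j\le d$, be the Frobenius eigenvalues on the primitive middle cohomology of $V_{\cc}$.
Here $d$ depends only on $m$, and $|\alpha_{\cc,j}(p)|=1$.
For $\cc\in\mathcal{S}_1$ and $\Re(s)>1$, put
\[
L(s,\cc)=\prod_{p\nmid\Delta(\cc)}\ \prod_{j=1}^{d}(1-\alpha_{\cc,j}(p)p^{-s})^{-1}.
\]

\begin{hypothesis}[HW]\label{HW}
For every $\cc\in\mathcal{S}_1$, the function $L(s,\cc)$ continues meromorphically to $\Re(s)>\frac12$, where it has no zero, and no pole except possibly at $s=1$.
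In this half-plane, $(s-1)^dL(s,\cc)\ll(|\cc||s|)^{A}$, with $A$ and the implied constant depending only on $F$.
\end{hypothesis}

This is the part of Hooley's Hypothesis HW (see \cite[\S6]{Hoo86}, \cite[\S4]{HB98}, \cite{Hoo14}) that we use.
The growth bound is the usual consequence of the functional equation and the Phragm\'en--Lindel\"of principle.
The hypothesis is open, so the next three results are conditional.

\begin{theorem}\label{seven}
Let $m=7$ and assume HW for $F$. Then for every $w\in C_c^\infty(\RR^7)$,
\[
N_{F,w}(B)=\mathfrak{S}\,\sigma_\infty(w)B^4+O(B^{4-1/80+\eps}).
\]
Moreover, $V$ satisfies the Hasse principle and weak approximation.
\end{theorem}

\begin{theorem}\label{six}
Let $m=6$ and assume HW for $F$. Then $N_F(B)\ll B^{3+\eps}$.
\end{theorem}

The exponent $3$ is the one predicted by Batyrev and Manin. It is attained whenever $V$ contains a rational plane.

\begin{corollary}\label{values}
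Let $G$ be a nonsingular ternary integral cubic form, and assume HW for $G(\x)-G(\y)$.
Then $G$ represents $\gg X^{1-\eps}$ of the integers in $[1,X]$.
\end{corollary}

For $m=8$, the proof gives \eqref{HL} under HW with error $O(B^{14/3+\eps})$.
No condition relating $w$ to the Hessian of $F$ is needed in any of these results.
Without HW we obtain the following bound, which we also need for Theorem~\ref{seven}. It may be compared with the dimension growth bound $B^{m-2+\eps}$.

\begin{theorem}\label{uncond}
Unconditionally, $N_F(B)\ll B^{3(m-1)/4+\eps}$ for $m\in\{6,7,8\}$.
\end{theorem}

We use the double Kloosterman refinement of \cite{Hoo86,HB98,Hoo14}. It meets three obstacles, which we treat as follows.

First, the sums to cube-full moduli $r$ are large near the Hessian of $F$, as are the oscillatory integrals.
We majorize the sums by functions of $\cc\bmod r^{1/3}$ (roughly), whose mean values are small enough to be summed over all $r$ with no loss.
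Cube-root majorants, and their combination with dimension growth bounds in translated boxes, appear in the proof of the Artin--Davenport conjecture by Bonolis, Browning, Glas and Wang \cite{BBGW26}, which concerns arbitrary cubic forms in at least ten variables.
The point here is the loss-free mean value in Proposition~\ref{majorant}.

Second, some singular sections $V_{\cc}$ fail square-root cancellation over $\FF_p$.
Wang \cite{Wan23} confines these failures to the singular locus of the dual variety.
We show that the components of that locus of maximal dimension have degree at least four. A theorem of Salberger then shows that their contribution is acceptable, with nothing to spare.

Third, for odd $m$ the relevant Dirichlet series is $L(s,\cc)$ rather than $1/L(s,\cc)$.
It is expected to have a pole whenever $V_{\cc}$ has an extra algebraic cycle over $\QQ$.
We do not count such $\cc$. Instead we reproduce all the polar terms at once by a sum over smaller moduli, and then reverse the Poisson summation.
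To our knowledge this device is new.

In \S\ref{SEC:back} we collect conventions and known results, and \S\ref{SEC:geom} contains the geometry.
The majorants are constructed in \S\ref{SEC:maj} and averaged in \S\ref{SEC:avg}.
Theorems~\ref{six} and~\ref{uncond} are proved in \S\ref{SEC:delta}, and the asymptotic of Theorem~\ref{seven} in \S\ref{SEC:poles}.
Appendix~\ref{SEC:app} deduces the remaining statements.

\section{General background}\label{SEC:back}

\begin{definition}[Conventions]
We write $|\x|$ for the sup norm, $e(t)=e^{2\pi it}$, $e_q(t)=e(t/q)$, and $\rho(q)=\prod_{p^k\|q}p^{\lfloor k/3\rfloor}$.
A star restricts a sum to reduced residues.
The small number $\eps>0$ may change from line to line, and $A$ is arbitrarily large.
Implied constants may depend on $F,w,\eps,A$, and a prime is \emph{large} if it exceeds a suitable constant depending on $F$.
An estimate involving an auxiliary weight $v\in C_c^\infty(\RR^m)$ is uniform for $v$ supported in a fixed compact set, up to a factor $\|v\|_{C^k}$ with $k$ fixed.
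\end{definition}

Let $H(\x)$ be the Hessian matrix of $F$. We have $H(\x)\y=H(\y)\x$, $H(\x)\x=2\grad F(\x)$, and
\begin{equation}\label{taylor}
\begin{split}
F(\x+\y)&=F(\x)+\y\cdot\grad F(\x)+\tfrac12\y^tH(\x)\y+F(\y),\\
\grad F(\x+\y)&=\grad F(\x)+H(\x)\y+\grad F(\y).
\end{split}
\end{equation}
In characteristic $0$ or large $p$, the map $\grad F\colon\Aff^m\to\Aff^m$ is finite and vanishes only at $\bm0$.
Let $E_{\cc}(p)=\#V_{\cc}(\FF_p)-\#\PP^{m-3}(\FF_p)$.

\begin{theorem}[{Wang \cite[Theorem~1.1, Propositions~2.7 and~4.4]{Wan23}}]\label{wang}
The form $\Delta$ is absolutely irreducible of degree $3\cdot2^{m-2}$, and defines the dual variety $V^\vee$.
The cone $\grad\Delta=\bm0$ in $\Aff^m_\QQ$ has dimension $m-2$.
If $p\nmid\grad\Delta(\cc)$, then $E_{\cc}(p)\ll p^{(m-3)/2}$.
\end{theorem}

\begin{theorem}[{Salberger \cite[Theorem~0.4]{Sal23}}]\label{salb}
Let $f\in\ZZ[y_1,\dots,y_n]$, $n\ge3$, have absolutely irreducible leading form of degree $\ge4$.
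For $R\ge1$, it has $O_{n,\deg f,\eps}(R^{n-2+\eps})$ integer zeros with $|\y|\le R$.
\end{theorem}

\begin{theorem}[{Deligne; Katz \cite[Theorem~4]{Kat99}}]\label{katz}
Let $p>3$, and let $f\in\FF_p[y_1,\dots,y_\kappa]$ have degree $\le3$ and cubic part $f_3$.
If the cone $\grad f_3=\bm0$ in $\Aff^\kappa$ has dimension $\sigma$, then $\sum_{\y\in\FF_p^\kappa}e_p(f(\y))\ll_\kappa p^{(\kappa+\sigma)/2}$.
\end{theorem}

For $\gcd(a,q)=1$ and $v\in C_c^\infty(\RR^m)$, define
\begin{gather*}
S_{\cc}(q,a)=\sum_{\x\bmod q}e_q(aF(\x)+\cc\cdot\x),\qquad
S_{\cc}(q)=\sumstar_{a\bmod q}S_{\cc}(q,a),\qquad
\Sn_{\cc}(q)=\frac{S_{\cc}(q)}{q^{(m+1)/2}},\\
J_v(t,\uu)=\int_{\RR^m}v(\y)\,e(tF(\y)-\uu\cdot\y)\,d\y.
\end{gather*}
For coprime $q_1,q_2$ we have $S_{\cc}(q_1q_2,a)=S_{\cc}(q_1,aq_2^2)S_{\cc}(q_2,aq_1^2)$, so $S_{\cc}(q)$ is multiplicative.
Poisson summation gives, for $Y>0$,
\begin{equation}\label{poisson}
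\sum_{\x\in\ZZ^m}v(\x/Y)\,e\bigl((a/q+t/Y^3)F(\x)\bigr)=(Y/q)^m\sum_{\cc\in\ZZ^m}S_{\cc}(q,a)J_v(t,Y\cc/q).
\end{equation}
Fourier inversion in $\log u$, after inserting a smooth cutoff, gives
\begin{equation}\label{separate}
v(u\y)=\int_\RR v_\tau(\y)u^{i\tau}\,d\tau\quad(\tfrac12\le u\le2),\qquad \|v_\tau\|_{C^k}\ll_k(1+|\tau|)^{-A},
\end{equation}
where the $v_\tau$ are smooth and supported in a fixed compact set.
The next two lemmas are standard (cf.~\cite{HB83,HB98}).

\begin{lemma}\label{basic}
\begin{enumerate}
\item If $q$ is cube-free, then $S_{\cc}(q,a)\ll q^{m/2+\eps}$, and so $\Sn_{\cc}(q)\ll q^{1/2+\eps}$.
\item If $p\nmid\grad\Delta(\cc)$, then $\Sn_{\cc}(p)\ll1$.
\item If $p\nmid\Delta(\cc)$, then $\Sn_{\cc}(p)=(-1)^{m-1}\sum_j\alpha_{\cc,j}(p)+O(p^{-1/2})$, and $S_{\cc}(p^k)=0$ for $k\ge2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $q=p$, (1) is Theorem~\ref{katz}.
For $q=p^2$, only the $O(1)$ classes $\x\bmod p$ with $a\grad F(\x)+\cc\equiv\bm0$ contribute.
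If $p\nmid\cc$, then homogeneity gives
\[
S_{\cc}(p)=p^2E_{\cc}(p)-p\bigl(\#V(\FF_p)-\#\PP^{m-2}(\FF_p)\bigr)=p^2E_{\cc}(p)+O(p^{m/2}).
\]
This proves (2) and the first part of (3).
For $k\ge2$, only pairs $(a,\x)$ with $p\mid F(\x)$ and $p\mid a\grad F(\x)+\cc$ contribute to $S_{\cc}(p^k)$.
When $p\nmid\cc$, such an $\x$ is a singular point of $V_{\cc}$ modulo $p$.
\end{proof}

\begin{lemma}\label{series}
Assume HW and let $\cc\in\mathcal{S}_1$.
Then $\Phi(s,\cc)=\sum_{\gcd(q,\Delta(\cc))=1}\Sn_{\cc}(q)q^{-s}$ continues holomorphically to $\Re(s)>\frac12$, except for a possible pole of order $\le d$ at $s=1$ when $m$ is odd.
If $\Re(s)\ge\frac12+\eps$ and $|s-1|\ge\frac14$, then $\Phi(s,\cc)\ll(|\cc||s|)^\eps$.
\end{lemma}

\begin{proof}
By Lemma~\ref{basic}(3), $\Phi(s,\cc)$ is $L(s,\cc)^{(-1)^{m-1}}$ times an Euler product that is holomorphic and $O_\eps(1)$ for $\Re(s)\ge\frac12+\eps$.
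Let $n\le d$ be the order of the pole of $L(s,\cc)$.
Apply the Borel--Carath\'eodory and three circles theorems to $\log\bigl((\frac{s-1}{s+1})^nL(s,\cc)\bigr)$, as in \cite[Theorem~14.2]{Tit86}.
This gives $L(s,\cc)^{\pm1}\ll(|\cc||s|)^\eps$ in the stated region.
\end{proof}

\section{Geometry of the Hessian and the dual variety}\label{SEC:geom}

For a linear subspace $K$ of $\Aff^m$, let $\sigma(K)$ be the dimension of the cone $\{\y\in K:\grad F(\y)\in K^\perp\}$, on which $F|_K$ is singular.
Since $\grad F$ is finite,
\begin{equation}\label{sigma}
\sigma(K)\le\min(\dim K,\,m-\dim K).
\end{equation}
Part (1) below is the diagonal argument of \cite{HB83}. Part (2) extends Hooley's theorem that $F\nmid\det H$.

\begin{lemma}\label{dims}
Let $p$ be large. Then the following hold over $\FF_p$.
\begin{enumerate}
\item For every subspace $K$, we have $\#\{(\y,\y')\in K^2:H(\y)\y'=\bm0\}\le2^mp^{\dim K}$.
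\item $\#\{(\x,\y):H(\x)\y=\bm0,\ F(\x)=0,\ \x\ne\bm0\}\ll p^{m-1}$.
\item $\#\{(\x,\y):H(\x)\y=\bm0,\ F(\x)=F(\y)=0,\ \x\ne\bm0,\ \y\ne\bm0\}\ll p^{m-2}$.
\item $\#\{\x:\dim\ker H(\x)=\kappa,\ \sigma(\ker H(\x))=\sigma\}\ll p^{m-\kappa-\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone in (1) meets the diagonal of $K^2$ only at the origin, so it has dimension $\le\dim K$. B\'ezout's theorem gives the constant.
The other three sets are constructible over $\ZZ$, so it is enough to bound their dimensions over $\CC$.

Suppose $H(\x)\y=\bm0$, and put $\uu_\pm=\x\pm\y$.
By \eqref{taylor}, $F(\uu_\pm)=F(\x)\pm F(\y)$, and the two vectors $\grad F(\uu_\pm)$ have a common value $\cc$.
The map $(\x,\y)\mapsto\cc$ has finite fibers.
So at a general point of any irreducible component $Y$ of the set in (2) or (3), the differential $d\cc$ has rank $\dim Y$.
Differentiating $3F(\uu_\pm)=\cc\cdot\uu_\pm$ gives $\uu_\pm\cdot d\cc=2\,dF(\uu_\pm)$. Hence
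\[
\x\cdot d\cc=2\,dF(\x),\qquad \y\cdot d\cc=2\,dF(\y)\qquad\text{on }Y.
\]
In (2), $\x\cdot d\cc=0$, so $\dim Y\le m-1$.
In (3), also $\y\cdot d\cc=0$. The vectors $\x,\y$ are independent because $H(\x)\x\ne\bm0$, so $\dim Y\le m-2$.

For (4), consider the cone $\{(\x,\y,\z):H(\x)\y=\bm0,\ H(\x)\z+\grad F(\y)=\bm0\}$.
At a point with $\x=2\z$, we get $\grad F(\x+\y)=\bm0$ from \eqref{taylor}. Then $\y=-\x$, so $H(\x)\x=\bm0$ and $\x=\bm0$.
Thus the cone has dimension $\le m$.
The image of $H(\x)$ is $(\ker H(\x))^\perp$, so the fiber over a point $\x$ as in (4) has dimension $\sigma+\kappa$.
\end{proof}

For $\x\in\ZZ_p^m$ and $j\ge0$, let $K_j(\x)\subseteq\FF_p^m$ be the reduction of $\{\y\in\ZZ_p^m:H(\x)\y\equiv\bm0\bmod p^j\}$.
It depends only on $\x\bmod p^j$. Put $\kappa_j=\dim K_j(\x)$.
For odd $p$, a change of variables in $\mathrm{GL}_m(\ZZ_p)$ makes $H(\x)$ diagonal, with entries $u_lp^{e_l}$, where $u_l\in\ZZ_p^\times$ and $0\le e_l\le\infty$.
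Then $K_j(\x)$ is spanned by the coordinate vectors with $e_l\ge j$, and
\begin{equation}\label{smith}
\kappa_1+\dots+\kappa_j=\sum_l\min(e_l,j).
\end{equation}
We write $\EE$ for the average over $\x\in\ZZ_p^m$.
The following is a $p$-adic form of Davenport's tangent space argument, which Rydin Myerson \cite{RM19} developed over $\RR$.

\begin{lemma}\label{digits}
If $p$ is large and $j\ge0$, then the average of $p^{\kappa_{j+1}}$ over any residue class $\x\bmod p^j$ is at most $2^m$.
\end{lemma}

\begin{proof}
Fix $\x$, diagonalize $H(\x)$, and put $K=K_j(\x)$.
Any $\y\in K_{j+1}(\x+p^j\z)$ lies in $K$ and satisfies
\[
u_lp^{e_l-j}y_l+(H(\y)\z)_l\equiv0\bmod p\qquad\text{whenever }e_l\ge j.
\]
For fixed $\y$, this is an affine-linear system in $\z$ whose rank is that of $H(\y)$ on $K$.
So the proportion of $\z$ solving it is at most $p^{-\dim K}\#\{\y'\in K:H(\y)\y'=\bm0\}$.
Sum over $\y\in K$ and apply Lemma~\ref{dims}(1).
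\end{proof}

\begin{proposition}\label{integrable}
For every place $\wp$ of $\QQ$, the function $|\det H(\x)|_\wp^{-1/2}$ is locally integrable on $\QQ_\wp^m$.
\end{proposition}

\begin{proof}
Let $p$ be large. By Lemma~\ref{digits}, $\EE[p^{\kappa_1+\dots+\kappa_j}]\le2^{mj}$.
If $p^j\mid\det H(\x)$, then $\kappa_1+\dots+\kappa_j\ge j$ by \eqref{smith}. So such $\x$ have measure at most $(2^m/p)^j$.
Hence $|\det H|_p^{-3/4}$ is integrable on $\ZZ_p^m$ for all large $p$.

Now take an embedded resolution $\pi$ of $\det H=0$ over $\QQ$, with simple normal crossings (cf.~\cite{Igu00}).
For each component $E$ of the total transform, let $a_E$ and $b_E-1$ be the orders of $\pi^*\det H$ and $\pi^*d\x$ along $E$.
Choose a closed point of $E$ lying on no other component.
For infinitely many $p$, it gives a $\QQ_p$-point lying over $\ZZ_p^m$.
Integrability near such a point forces $b_E>\frac34a_E$.
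At any place, the pullback of $|\det H|_\wp^{-1/2}\,d\x$ is locally monomial, with exponents $b_E-1-\frac12a_E>-1$.
Since $\pi$ is proper, the result follows.
\end{proof}

\begin{lemma}\label{degree}
Every irreducible subvariety $Y\subseteq V^\vee_\CC$ of dimension $m-3$ has degree at least $4$.
\end{lemma}

\begin{proof}
The Gauss map $V\to V^\vee$ is finite and given by quadrics.
Choose a prime divisor $D\subseteq V$ mapping onto $Y$, say with degree $n$.
By the Lefschetz theorem, $D$ is cut out by a form of some degree $k\ge1$.
The projection formula gives $n\deg Y=3k\cdot2^{m-3}$.
So it suffices to show that $n<k\cdot2^{m-3}$.

Let $\cc\in Y$ be general. Then $V_{\cc}$ is singular at $n$ distinct points of $D$.
Let $\Pi$ be the hyperplane $\cc\cdot\x=0$ if $k\ge2$, and its intersection with the hyperplane containing $D$ if $k=1$.
With $l=\dim\Pi$, we have $l\ge m-3$ and $2^l\le k\cdot2^{m-3}$.
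The singular locus of $V_{\cc}$ is finite and is cut out by quadrics in the hyperplane $\cc\cdot\x=0$.
So our $n$ points lie on a zero-dimensional complete intersection $\Gamma\subseteq\Pi$ of $l$ quadrics, and $n\le2^l$.

Suppose $n=2^l$. Then $\Gamma$ is reduced, and $F|_\Pi$ vanishes to order two at each of its points.
The square of a complete intersection ideal is unmixed, so $F|_\Pi\in I_\Gamma^2$.
This ideal contains no nonzero cubic. Thus $\Pi\subseteq V$, which is impossible because $l>\frac12\dim V$.
\end{proof}

\begin{proposition}\label{count}
Uniformly in $\cc_0\in\ZZ^m$, integers $\rho\ge1$ and reals $R\ge1$, the number of $\y\in\ZZ^m$ with $|\y|\le R$ and $\Delta(\cc_0+\rho\y)=0$ is $O(R^{m-2+\eps})$.
The number with $\grad\Delta(\cc_0+\rho\y)=\bm0$ is $O(R^{m-3+\eps})$.
\end{proposition}

\begin{proof}
The first claim follows from Theorems~\ref{wang} and~\ref{salb}.
For the second, let $Y$ be a geometric component of the cone $\grad\Delta=\bm0$.
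If $\dim Y\le m-3$, the trivial bound suffices.
It also suffices if $Y$ is not defined over $\QQ$, after intersecting $Y$ with a conjugate.
Otherwise, fix an integral linear map $\pi\colon\Aff^m\to\Aff^{m-1}$ that is finite on $Y$ and birational onto its image.
By Lemma~\ref{degree}, $\pi(Y)$ is defined by an absolutely irreducible form $g$ of degree $\ge4$.
Apply Theorem~\ref{salb} to the polynomial $g(\pi\cc_0+\rho\z)$ in $m-1$ variables.
\end{proof}

\section{Establishing majorants at the cube-root scale}\label{SEC:maj}

\begin{proposition}\label{majorant}
\begin{enumerate}
\item For $\gcd(a,q)=1$, we have $|S_{\cc}(q,a)|\le q^{m/2}M_{q,a}(\cc)$, where $M_{q,a}$ is periodic modulo $\rho(q)$ and has mean value $O(q^\eps)$.
\item For cube-full $r$, we have $|\Sn_{\cc}(r)|\le r^{1/2}M_r(\cc)$, where $M_r$ is periodic modulo $\rho(r)$ and has mean value $O(r^\eps/\rad(r))$.
\end{enumerate}
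\end{proposition}

The factor $1/\rad(r)$ matters because Rankin's trick gives
\begin{equation}\label{rankin}
\sum_{r\le R}1/\rad(r)\ll R^\eps.
\end{equation}
The proof of Proposition~\ref{majorant} rests on two lemmas.
In both, $p$ is large and $k=3j+i$, with $j\ge1$ and $i\in\{0,1,2\}$. We put
\[
\sigma_j=\sigma(K_j(\x)),\qquad \omega(\x)=p^{(\kappa_1+\dots+\kappa_j+i\sigma_j)/2}.
\]
This weight depends only on $\x\bmod p^j$.

\begin{lemma}\label{packet}
For $p\nmid a$ and any $\x$,
\[
\sum_{\substack{\x'\bmod p^k\\ \x'\equiv\x\bmod p^j}}e_{p^k}(aF(\x')+\cc\cdot\x')\ll p^{km/2}\,\omega(\x)\,\bm1_{p^j\mid a\grad F(\x)+\cc}.
\]
\end{lemma}

\begin{proof}
Write $\x'=\x+p^j\y$ and use \eqref{taylor}.
Translating $\y$ by multiples of $p^{j+i}$ shows that the sum vanishes unless $a\grad F(\x)+\cc=p^j\bb$ with $\bb$ integral.
In that case its modulus is $p^{jm}|\mathcal{G}|$, where, after diagonalizing $H(\x)$,
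\[
\mathcal{G}=\sum_{\y\bmod p^{j+i}}e_{p^{j+i}}\Bigl(\bb\cdot\y+\sum_{e_l<j}\tfrac a2u_lp^{e_l}y_l^2+p^jP(\y)\Bigr).
\]
Here $P$ is $aF$ plus a quadratic form in the variables with $e_l\ge j$.
By \eqref{smith}, we must show that
\begin{equation}\label{Ggoal}
\mathcal{G}\ll p^{i\sigma_j/2}\prod_lp^{(j+i+\min(e_l,j))/2}.
\end{equation}
If $i=0$, this is the bound for a product of Gauss sums.

Let $i\in\{1,2\}$, and write $\y=\z+p\y'$, with $\z$ running over representatives modulo $p$.
Then $p^jP(\y)\equiv p^jP(\z)+p^{j+1}\grad P(\z)\cdot\y'\bmod p^{j+2}$, so the sum over $\y'$ factors over the coordinates.

If $e_l<j$, the $l$th factor is, up to a phase, the part $y_l\equiv z_l\bmod p$ of a Gauss sum with linear coefficient $b_l+p^j\partial_lP(\z)$.
Since $j+i-e_l\ge2$, it vanishes unless $b_l+au_lp^{e_l}z_l\equiv0\bmod p^{e_l+1}$, and then has modulus $p^{(j+i+e_l)/2}$.
So these $z_l$ are determined, and what remains is a sum over $K=K_j(\x)$.

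If $e_l\ge j$, the $l$th factor is $p^{j+i-1}e_{p^{j+i}}(b_lz_l)$ when
\begin{equation}\label{crit}
b_l+p^j\partial_lP(\z)\equiv0\bmod p^{j+i-1},
\end{equation}
and is zero otherwise.

\emph{Case~1: $i=1$.}
Then \eqref{crit} says $p^j\mid b_l$, and the factors with $e_l<j$ do not depend on the remaining coordinates of $\z$.
The sum over $K$ is an exponential sum modulo $p$ whose phase has cubic part $aF|_K$.
It is $O(p^{(\kappa_j+\sigma_j)/2})$ by Theorem~\ref{katz}.

\emph{Case~2: $i=2$.}
If \eqref{crit} is soluble, it is a system of equations of degree $\le2$ on $K$, with quadratic parts $a\grad(F|_K)$.
Intersecting with the hyperplane at infinity shows that its solution set has dimension $\le\sigma_j$.
So it has $O(p^{\sigma_j})$ solutions.

In both cases, the coordinates with $e_l\ge j$ contribute $O(p^{(2j+i)\kappa_j/2+i\sigma_j/2})$. This proves \eqref{Ggoal}.
\end{proof}

\begin{lemma}\label{mean}
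We have $\EE[\omega]\ll2^{mj}$ and $\EE[\omega\cdot\bm1_{p\mid F(\x)}]\ll2^{mj}p^{-1}$.
\end{lemma}

\begin{proof}
\emph{Case~1: $j=1$.}
Here $\omega\le p^{\kappa_1/2+\sigma_1}$.
By Lemma~\ref{dims}(4), the $\x$ with $\kappa_1=\kappa$ contribute $O(p^{-\kappa/2})$ to $\EE[\omega]$.
This gives the first bound, and the second bound for $\kappa_1\ge2$.
The $\x$ with $p\mid F(\x)$ and $\kappa_1=0$ contribute $O(p^{-1})$.
Those with $(\kappa_1,\sigma_1)=(1,0)$ contribute $O(p^{1/2-2})$, by Lemma~\ref{dims}(2).
If $(\kappa_1,\sigma_1)=(1,1)$, then $F$ vanishes on $K_1(\x)$, so these $\x$ contribute $O(p^{3/2-3})$ by Lemma~\ref{dims}(3).

\emph{Case~2: $j\ge2$.}
Since $\sigma_j\le\kappa_j\le\kappa_1$, we have $\omega\le p^{\kappa_1+\dots+\kappa_j}$.
By Lemma~\ref{digits}, the average of $p^{\kappa_2+\dots+\kappa_j}$ over any class modulo $p$ is at most $2^{m(j-1)}$, and $\EE[p^{\kappa_1}]\le2^m$.
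The first bound follows.
Lemma~\ref{dims}(2) gives $\EE[p^{\kappa_1}\bm1_{p\mid F(\x),\,p\nmid\x}]\ll p^{-1}$, which handles $p\nmid\x$ in the second bound.
Finally, \eqref{sigma} gives $\sigma_j\le\kappa_j/2+m/4$.
So for $p\mid\x$ we have $\omega\le p^{3m/4+\kappa_2+\dots+\kappa_j}$, and this class contributes at most $2^{mj}p^{-m/4}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{majorant}]
By multiplicativity we may work with $q=p^k$.
For $k\le2$, Lemma~\ref{basic}(1) gives a constant majorant. So let $k\ge3$.

Suppose first that $p>p_0$, where $p_0$ is sufficiently large in terms of $F$ and $\eps$.
Summing Lemma~\ref{packet} over $\x\bmod p^j$ gives a majorant $M_{q,a}$ of period $p^j$ and mean value $O(\EE[\omega])$.
The Ramanujan sum over $a$ in $S_{\cc}(p^k)$ vanishes unless $p\mid F(\x)$.
So for $M_{p^k}$ we may keep only those classes, and average over $a$. The mean value is then $O(\EE[\omega\bm1_{p\mid F(\x)}])$.
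By Lemma~\ref{mean} and the choice of $p_0$, the two means are at most $p^{k\eps}$ and $p^{k\eps-1}$.

For $p\le p_0$, it suffices to prove (1) with mean value $O_p(1)$.
Take $j=\lceil k/3\rceil$, so that $k\ge2j$.
On a class $\x+p^j\y$, the phase is quadratic in $\y$ modulo $p^k$.
As before, the sum over this class vanishes unless $p^j\mid a\grad F(\x)+\cc$, and then it is $p^{jm}$ times a Gauss sum modulo $p^{k-2j}$.
Squaring and differencing bounds it by
\[
p^{km/2}\,\#\{\y\bmod p^{k-2j}:H(\x)\y\equiv\bm0\}^{1/2}\le p^{km/2}|\det H(\x)|_p^{-1/2}.
\]
This holds for every representative $\x\in\ZZ_p^m$ of the class, so we may average over $\x$.
Proposition~\ref{integrable} gives a majorant of period $p^j$ and mean value $O_p(1)$.
Taking a maximum over at most $p^m$ translates reduces the period to $p^{\lfloor k/3\rfloor}$.
\end{proof}

The real place behaves in the same way. From now on, $T=1+|t|$.

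\begin{proposition}\label{arch}
\begin{enumerate}
\item $J_v(t,\uu)\ll T^{-m/6}(1+|\uu|/T)^{-A}$.
\item If $\beta>0$, $Z\ge T^{2/3}/\beta$ and $f\colon\ZZ^m\to\CC$, then
\[
\sum_{\cc}|J_v(t,\beta\cc)f(\cc)|\ll T^{-m/6}\sup_{\mathcal{C}}\sum_{\cc\in\mathcal{C}}|f(\cc)|,
\]
where $\mathcal{C}$ runs over the translates of $[0,Z]^m$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Proposition~\ref{integrable}, both parts follow from
\begin{equation}\label{master}
J_v(t,\uu)\ll T^{-m/6}\int_{|\y|\ll1}|\det H(\y)|^{-1/2}\bigl(1+T^{-2/3}|t\grad F(\y)-\uu|\bigr)^{-A}\,d\y.
\end{equation}
This is clear for $|t|\le1$, so let $|t|>1$ and $\delta=|t|^{-1/3}$.
Fix $\psi\in C_c^\infty(\RR^m)$ of integral $1$. Replace $\y$ by $\y+\delta\z$ in $J_v$, and integrate against $\psi(\z)\,d\z$.
By \eqref{taylor}, $|J_v(t,\uu)|\le\int_{|\y|\ll1}|I[g_{\y}]|\,d\y$, where
\begin{gather*}
I[g]=\int g(\z)\,e(\tfrac12\z^tM\z+\bb\cdot\z)\,d\z,\qquad g_{\y}(\z)=\psi(\z)v(\y+\delta\z)e(\pm F(\z)),\\
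M=t\delta^2H(\y),\qquad \bb=\delta(t\grad F(\y)-\uu).
\end{gather*}
The functions $g_{\y}$ have bounded support and bounded derivatives.
The Fourier transform of $e(\frac12\z^tM\z)$ has constant modulus $|\det M|^{-1/2}$, so $|I[g]|\le|\det M|^{-1/2}\|\widehat g\|_{L^1}$.
Integration by parts gives $b_lI[g]=-I[(M\z)_lg+\partial_lg/2\pi i]$, and $M\ll T^{1/3}$.
Iterating, $I[g_{\y}]\ll|\det M|^{-1/2}(1+T^{-1/3}|\bb|)^{-A}$, which gives \eqref{master}.
\end{proof}

\section{Establishing averages over short cubes}\label{SEC:avg}

In this section $1\le N\le Z^3\le B^3$. For $f\colon\ZZ^m\to\CC$, put
\[
\|f\|_Z=\sup_{\mathcal{C}}\sum_{\cc\in\mathcal{C},\ |\cc|\le B}|f(\cc)|,
\]
with $\mathcal{C}$ running over the translates of $[0,Z]^m$.
Note that $Z/\rho(r)\ge(N/r)^{1/3}\gg1$ for $r\le2N$.

\begin{proposition}\label{singular}
Unconditionally, $\bigl\|\bm1_{\cc\in\mathcal{S}_0}\sum_{q\le2N}|\Sn_{\cc}(q)|\bigr\|_Z\ll B^\eps Z^mN^{1/2}$.
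\end{proposition}

\begin{proof}
Write $q=q_1q_2^2r$ with pairwise coprime factors, where $q_1,q_2$ are square-free and $r$ is cube-full.
Fix $r$, and put $X=2N/r$.
By Lemma~\ref{basic}, $\Sn_{\cc}(q_1q_2^2)\ll B^\eps\gcd(q_1,\grad\Delta(\cc))^{1/2}q_2$. Hence
\[
\sum_{q_1q_2^2\le X}|\Sn_{\cc}(q_1q_2^2)|\ll B^\eps\bigl(X+X^{3/2}\bm1_{\grad\Delta(\cc)=\bm0}\bigr).
\]
Sum this over the $\cc\in\mathcal{C}\cap\mathcal{S}_0$ in one residue class modulo $\rho(r)$.
With $R=Z/\rho(r)\gg X^{1/3}$, Proposition~\ref{count} bounds the result by
\[
B^\eps(R^{m-2}X+R^{m-3}X^{3/2})\ll B^\eps R^mX^{1/2}.
\]
Now multiply by $r^{1/2}M_r(\cc)$, which is constant on the class, and sum over the classes.
By Proposition~\ref{majorant}(2), we get $O(B^\eps Z^mN^{1/2}/\rad(r))$. Finally, apply \eqref{rankin}.
\end{proof}

For a function $W$, let $\Sigma_{\cc}(W,N)=\sum_q\Sn_{\cc}(q)W(q/N)$.

\begin{proposition}\label{smooth}
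Let $W$ be smooth and supported in $[\frac12,2]$, with $\|W\|_{C^2}\le1$.
\begin{enumerate}
\item Unconditionally, $\|\Sigma_{\cc}(W,N)\|_Z\ll B^\eps Z^mN$.
\item If $m$ is even and HW holds, then $\|\Sigma_{\cc}(W,N)\|_Z\ll B^\eps Z^mN^{1/2}$.
\item Suppose $m$ is odd and HW holds. For $1\le\lambda\le N$, there is a function $W'\ll B^\eps\lambda$, supported in $[1,2]$ and independent of $\cc$, such that
\[
\|\Sigma_{\cc}(W,N)-\Sigma_{\cc}(W',N/\lambda)\|_Z\ll B^\eps Z^m(\lambda N)^{1/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Proposition~\ref{singular} handles $\cc\in\mathcal{S}_0$ in all three parts; in (3), apply it to the two terms separately.
Let $\cc\in\mathcal{S}_1$ with $|\cc|\le B$.
Write $q=bq'$, where $b\mid\Delta(\cc)^\infty$ and $\gcd(q',\Delta(\cc))=1$.
There are $O(B^\eps)$ choices for the cube-free part of $b\le2N$.
So Lemma~\ref{basic}(1) and Proposition~\ref{majorant}(2) give
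\[
\Xi(\cc):=\sum_{b\le2N,\ b\mid\Delta(\cc)^\infty}b^{-1/2}|\Sn_{\cc}(b)|\ll B^\eps\sum_{\text{cube-full }r\le2N}M_r(\cc).
\]
By periodicity and \eqref{rankin}, $\|\bm1_{\mathcal{S}_1}\Xi\|_Z\ll B^\eps Z^m$.
It remains to bound the sum over $q'$ for fixed $b$, by $B^\eps b^{-1/2}$ times $N$, $N^{1/2}$ and $(\lambda N)^{1/2}$ respectively.

For (1), use $\Sn_{\cc}(q')\ll B^\eps$, from Lemma~\ref{basic}(3).
For (2), let $\widetilde W(s)=\int W(u)u^{s-1}\,du\ll|s|^{-2}$. The sum over $q'$ is
\[
\frac1{2\pi i}\int_{(2)}\Phi(s,\cc)\widetilde W(s)(N/b)^s\,ds.
\]
Move the contour to $\Re(s)=\frac12+\eps$ and apply Lemma~\ref{series}.

For (3), fix $W_0,\dots,W_{d-1}\in C_c^\infty((1,2))$ with $\int W_j(u)(\log u)^l\,du=\bm1_{j=l}$ for $0\le j,l<d$. Put
\[
W'=\sum_{j<d}W_j\int W(u/\lambda)(\log u)^j\,du,\qquad f(u)=W(u/\lambda)-W'(u).
\]
Then $\|W'\|_{C^2}\ll B^\eps\lambda$.
The Mellin transform $\widetilde f$ vanishes to order at least $d$ at $s=1$, so $\Phi(s,\cc)\widetilde f(s)$ has no pole.
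On $\Re(s)=\frac12+\eps$, we have $\widetilde f(s)\ll B^\eps\lambda|s|^{-2}$.
The same contour shift gives
\[
\sum_{q'}\Sn_{\cc}(q')f(\lambda bq'/N)\ll B^\eps\lambda\,(N/\lambda b)^{1/2},
\]
as required.
\end{proof}

\section{Analysis of the delta method}\label{SEC:delta}

Let $Q=B^{3/2}$. We use the delta method of \cite{DFI93}, in the form of \cite[Theorem~1, Lemmas~5 and~9]{HB96}.
There is a smooth function $h$ on $(0,\infty)\times\RR$, and a constant $c_Q=1+O(Q^{-A})$, such that for $n\in\ZZ$,
\[
\bm1_{n=0}=c_QQ^{-2}\sum_{q\ge1}\ \sumstar_{a\bmod q}e_q(an)\,h(q/Q,n/Q^2).
\]
The function $h(x,y)$ vanishes for $x>\max(1,2|y|)$, and
\begin{equation}\label{hbound}
\partial_x^i\partial_y^jh(x,y)\ll_{i,j}x^{-1-i-j}\bigl(x^A+\min(1,(x/|y|)^A)\bigr).
\end{equation}
For fixed $U\in C_c^\infty(\RR)$ and $x\ll1$, we have $\int U(y)h(x,y)\,dy=U(0)+O(x^A)$.

Choose $U$ equal to $1$ on $F(\operatorname{supp}w)\cup\{0\}$, and put $\phi(x,t)=\int U(y)h(x,y)e(-ty)\,dy$.
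Then $\phi(x,t)=0$ for $x\gg1$, and
\begin{equation}\label{phibound}
(x\partial_x)^i(t\partial_t)^j\phi(x,t)\ll_{i,j}(1+x|t|)^{-A},\qquad \phi(x,t)=1+O(\min(1,xT)).
\end{equation}
The first bound follows from \eqref{hbound} by integration by parts.
The second follows from $|e(-ty)-1|\ll|ty|$ and $\int|yU(y)h(x,y)|\,dy\ll x$.
Fourier inversion and \eqref{poisson} now give
\begin{equation}\label{delta}
N_{F,w}(B)=B^{m-3}\sum_{q\ge1}\sum_{\cc\in\ZZ^m}q^{-m}S_{\cc}(q)\int_\RR\phi(q/Q,t)J_w(t,B\cc/q)\,dt+O(1).
\end{equation}

\emph{The zero frequency.}
Propositions~\ref{singular} (with $Z=N^{1/3}$) and~\ref{arch}(1) give
\[
\sum_{N\le q\le2N}q^{-m}|S_{\bm0}(q)|\ll N^{1-m/6+\eps},\qquad J_w(t,\bm0)\ll T^{-m/6}.
\]
For $m=6$, the term $\cc=\bm0$ in \eqref{delta} is therefore $O(B^{3+\eps})$.
For $m\in\{7,8\}$, both
\[
\mathfrak{S}=\sum_{q\ge1}q^{-m}S_{\bm0}(q)\qquad\text{and}\qquad\sigma_\infty(w)=\int_\RR J_w(t,\bm0)\,dt
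\]
converge absolutely.
By \eqref{phibound}, $\phi(q/Q,t)-1\ll(qT/Q)^{m/6-1-\eps}$. So the term $\cc=\bm0$ equals
\begin{equation}\label{main}
\mathfrak{S}\,\sigma_\infty(w)B^{m-3}+O(B^{3m/4-3/2+\eps}).
\end{equation}

\emph{The nonzero frequencies.}
Insert a dyadic partition of unity $\sum_N\nu(q/N)$, where $\nu$ is smooth and supported in $[\frac12,2]$, and $1\le N\ll Q$.
Write $q=Nu$. Substituting $\y\mapsto u\y$ and $t\mapsto t/u^3$, and then using \eqref{separate}, we find that
\[
\int\phi(q/Q,t)J_w(t,B\cc/q)\,dt=\iint u^{m-3+i\tau}\phi(Nu/Q,t/u^3)\,J_{w_\tau}(t,B\cc/N)\,dt\,d\tau.
\]
The last factor no longer involves $q$.
Thus the terms $\cc\ne\bm0$ of \eqref{delta} contribute $\sum_N\iint\mathcal{E}\,dt\,d\tau$, where
\begin{equation}\label{Edef}
\mathcal{E}=B^{m-3}N^{-(m-1)/2}\sum_{\cc\ne\bm0}J_v(t,B\cc/N)\,\Sigma_{\cc}(W,N),
\end{equation}
with $v=w_\tau$ and $W(u)=\nu(u)u^{(m-5)/2+i\tau}\phi(Nu/Q,t/u^3)$. By \eqref{phibound},
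\[
\|W\|_{C^2}\ll(1+|\tau|)^2(1+N|t|/Q)^{-A}.
\]
The rapid decay of $w_\tau$ makes the $\tau$-integral harmless.

Put $R=NT$, and fix a small $\eta>0$; implied constants may depend on $\eta$.
The range $R>B^{3/2+\eta}$ is negligible by the decay of $W$.
The range $R<B^{1-\eta}$ is negligible by Proposition~\ref{arch}(1), since $\cc\ne\bm0$.
Also $\int_{|t|\le B^2}T^{-1}\,dt\ll\log B$.
So, at the cost of a factor $(\log B)^2$, it suffices to bound $T|\mathcal{E}|$ for an arbitrary weight $v$, when
\begin{equation}\label{range}
B^{1-\eta}\le R\le B^{3/2+\eta},\qquad\|W\|_{C^2}\le1.
\end{equation}
Set $Z=N^{1/3}B^\eta$. Then $T^{2/3}N/B=N^{1/3}R^{2/3}/B\le Z$.
The vectors $|\cc|>B$ are negligible by Proposition~\ref{arch}(1).
Hence Proposition~\ref{arch}(2) gives, for any $f\ll B^{O(1)}$,
\begin{equation}\label{transfer}
TB^{m-3}N^{-(m-1)/2}\sum_{\cc}|J_v(t,B\cc/N)f(\cc)|\ll B^{m-3+m\eta}R^{1-m/6}\,\frac{\|f\|_Z}{Z^mN^{1/2}}+1.
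\end{equation}

\begin{proof}[Proof of Theorem~\ref{uncond}]
Proposition~\ref{smooth}(1) and \eqref{transfer} give
\begin{equation}\label{trivialE}
T|\mathcal{E}|\ll B^{m-3+O(\eta)}R^{1-m/6}N^{1/2}.
\end{equation}
Since $N\le R\le B^{3/2+\eta}$, this is $O(B^{3(m-1)/4+O(\eta)})$.
The zero frequency is smaller.
Take $w\ge0$ with $w\ge1$ on $[-1,1]^m$, and take $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{six}]
For even $m$, Proposition~\ref{smooth}(2) removes the factor $N^{1/2}$ from \eqref{trivialE}.
When $m=6$, this gives $T|\mathcal{E}|\ll B^{3+O(\eta)}$. Choose $w$ and $\eta$ as before.
\end{proof}

When $m=8$, the same bound and $R\ge B^{1-\eta}$ give $T|\mathcal{E}|\ll B^{14/3+O(\eta)}$, as stated in the introduction.

\section{Analysis of the poles in seven variables}\label{SEC:poles}

Let $m=7$. For a weight $v$ and a real $Y\ge2$, put $G(\alpha)=\sum_{\x}v(\x/Y)e(\alpha F(\x))$.
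We need an unconditional estimate for $G$ summed over fractions whose denominators may exceed $Y^{3/2}$.
The mean square step in its proof is in the spirit of Jutila's circle method \cite{Jut92}.

\begin{lemma}\label{beyond}
Let $N,T\ge1$ with $Y^{1-2\eta}\le NT\le Y^2$.
For $N\le q\le2N$, let $|\beta_q|\le1$, and let $t_q$ be real with $1+|t_q|\asymp T$. Then
\[
\mathcal{D}:=\sum_{N\le q\le2N}\beta_q\sumstar_{a\bmod q}G(a/q+t_q/Y^3)\ll NY^{41/6+\eta}.
\]
\end{lemma}

\begin{proof}
We may assume that $Y$ is large.
For $\alpha\in\RR/\ZZ$, let $\mathfrak{h}(\alpha)$ be the minimum of $q(1+Y^3|\alpha-a/q|)$ over reduced fractions $a/q$.
Dirichlet's theorem gives $\mathfrak{h}\le2Y^{3/2}$, and the set $\{\mathfrak{h}\le X\}$ has measure $O(X^2Y^{-3})$.
Apply \eqref{poisson} at a minimizing fraction, followed by Propositions~\ref{majorant}(1) and~\ref{arch}(2) with $Z=2q^{1/3}$.
This yields $G(\alpha)\ll Y^{7+\eps}\mathfrak{h}(\alpha)^{-7/6}$.
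Put $X=Y^{1-4\eta}$ and $\mathfrak{M}=\{\mathfrak{h}\le X\}$, and let $\mathfrak{m}$ be the complement of $\mathfrak{M}$.
Summing dyadically in $\mathfrak{h}$,
\begin{equation}\label{arcs}
\int_{\mathfrak{M}}|G|\ll Y^{4+\eps}X^{5/6},\qquad\int_{\mathfrak{m}}|G|^2\ll Y^{11+\eps}X^{-1/3}.
\end{equation}

Choose $U\in C_c^\infty(\RR)$ equal to $1$ on $F(\operatorname{supp}v)$, and define
\[
\Psi(n)=U(n/Y^3)\sum_q\beta_q\,e(t_qn/Y^3)\sumstar_{a\bmod q}e_q(an).
\]
Then $\mathcal{D}=\sum_{\x}v(\x/Y)\Psi(F(\x))$.
The Ramanujan sum is at most $\gcd(q,n)$ in modulus. So $\Psi(0)\ll N^2$, and $\Psi(n)\ll NY^\eps$ for $n\ne0$.
By Poisson summation,
\[
\widehat\Psi(\alpha):=\sum_n\Psi(n)e(-\alpha n)=Y^3\sum_q\beta_q\sum_{a\in\ZZ,\ \gcd(a,q)=1}\widehat U\bigl(Y^3(\alpha-a/q)-t_q\bigr).
\]

We claim that $\widehat\Psi\ll Y^{-A}$ on $\mathfrak{M}$.
Let $\alpha=a_0/q_0+t_0/Y^3$ with $q_0(1+|t_0|)\le X$.
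It is enough to show that every argument of $\widehat U$ exceeds $Y^\eta$ in modulus.
Suppose the argument at $a/q$ does not.
If $a/q=a_0/q_0$, then $NT\ll q_0(1+|t_0|)Y^\eta\le Y^{1-3\eta}$, a contradiction.
Otherwise $|a/q-a_0/q_0|\ge1/qq_0$, whence
\[
Y^3\le qq_0(|t_0|+|t_q|+Y^\eta)\ll XNTY^\eta\le Y^{3-3\eta}.
\]
This is again a contradiction, and the claim follows.

Separating the terms with $F(\x)=0$, we have
\[
\mathcal{D}=\Psi(0)N_{F,v}(Y)+\int_0^1G(\alpha)\bigl(\widehat\Psi(\alpha)-\Psi(0)\bigr)\,d\alpha.
\]
Theorem~\ref{uncond} gives $N_{F,v}(Y)\ll Y^{9/2+\eps}$.
Parseval's identity gives $\int_0^1|\widehat\Psi-\Psi(0)|^2\ll N^2Y^{3+\eps}$.
Use the claim on $\mathfrak{M}$, and Cauchy--Schwarz on $\mathfrak{m}$. By \eqref{arcs},
\[
\mathcal{D}\ll Y^\eps\bigl(N^2Y^{9/2}+N^2Y^4X^{5/6}+NY^7X^{-1/6}\bigr).
\]
Since $N\le Y^2$, this is $O(NY^{41/6+\eta})$.
\end{proof}

\begin{proof}[Proof of the asymptotic in Theorem~\ref{seven}]
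By \eqref{main}, it suffices to show that $T|\mathcal{E}|\ll B^{4-1/80+O(\eta)}$ under \eqref{range}. Put
\[
\lambda=R^{1/3}B^{-1/40}\ge1,\qquad\text{so that}\qquad B^4R^{-1/6}\lambda^{1/2}=B^{4-1/80}.
\]
If $N\le\lambda$, then \eqref{trivialE} is enough.
Otherwise let $N'=N/\lambda$, take $W'$ from Proposition~\ref{smooth}(3), and define
\[
\mathcal{E}'=B^4N^{-3}\sum_{\cc\in\ZZ^7}J_v(t,B\cc/N)\,\Sigma_{\cc}(W',N').
\]
This sum includes $\cc=\bm0$.
Apply \eqref{transfer} to $f(\cc)=\bm1_{\cc\ne\bm0}\Sigma_{\cc}(W,N)-\Sigma_{\cc}(W',N')$.
Propositions~\ref{singular} and~\ref{smooth}(3) give
\[
T|\mathcal{E}-\mathcal{E}'|\ll B^{4+O(\eta)}R^{-1/6}\lambda^{1/2}=B^{4-1/80+O(\eta)}.
\]

Now read \eqref{poisson} from right to left, with $Y_q=Bq/N$ in place of $Y$:
\[
\mathcal{E}'=B^{-3}\sum_q(N/q)^4W'(q/N')\sumstar_{a\bmod q}\ \sum_{\x}v(\x/Y_q)\,e\bigl((a/q+t/Y_q^3)F(\x)\bigr).
\]
Let $Y=B/\lambda$. Then $Y_q/Y=q/N'\in[1,2]$, and $(N/q)^4W'(q/N')\ll B^\eps\lambda^5$.
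By \eqref{separate}, we may replace $v(\x/Y_q)$ by an integral of the functions $v_\tau(\x/Y)(N'/q)^{i\tau}$.
This leaves sums of the type in Lemma~\ref{beyond}, with $N'$ in place of $N$ and with $t_q=t(N'/q)^3$.

We check the hypothesis of that lemma.
For small $\eta$, \eqref{range} gives $Y\ge B^{1/2}$ and $R\lambda\le B^2$.
Since $N'T=R/\lambda$, it follows that $Y^{1-2\eta}\le YB^{-\eta}\le N'T\le Y^2$.
Therefore
\[
T|\mathcal{E}'|\ll B^{-3+O(\eta)}\lambda^5\cdot\frac R\lambda\Bigl(\frac B\lambda\Bigr)^{41/6}
=B^{23/6+O(\eta)}R\lambda^{-17/6}
=B^{23/6+17/240+O(\eta)}R^{1/18}.
\]
Finally, $R^{1/18}\le B^{1/12+\eta}$, and $\frac{23}6+\frac{17}{240}+\frac1{12}=4-\frac1{80}$.
\end{proof}

\appendix

\section{Qualitative deductions}\label{SEC:app}

\begin{proof}[Proof of the Hasse principle and weak approximation in Theorem~\ref{seven}]
Let $\Lambda=M\ZZ^7$ be a sublattice of finite index, and consider the form $F\circ M$.
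Its $L$-function at $\cc$ is $L(s,\operatorname{adj}(M)^t\cc)$, apart from Euler factors at primes dividing $\det M$.
These factors and their reciprocals are holomorphic and bounded on $\Re(s)>\frac12$.
So HW holds for $F\circ M$.
Let $\mu_p$ be the Leray measure on the cone $F=0$ in $\QQ_p^7$.
Writing the singular series as the usual product of local densities, the asymptotic for $F\circ M$ becomes
\begin{equation}\label{lattice}
\sum_{\x\in\Lambda:\,F(\x)=0}w(\x/B)=\Bigl(\sigma_\infty(w)\prod_p\mu_p(\Lambda\otimes\ZZ_p)+o(1)\Bigr)B^4.
\end{equation}
The product converges absolutely.

Suppose $V$ is everywhere locally soluble.
Fix a finite set $\mathcal{P}$ of primes, primitive zeros $\x_p\in\ZZ_p^7$ for $p\in\mathcal{P}$, a real zero $\x_\infty\ne\bm0$, and an integer $k\ge1$.
Let $w\ge0$ be supported near $\x_\infty$, with $w(\x_\infty)>0$. Then $\sigma_\infty(w)>0$.
For $p\in\mathcal{P}$, the set $\Omega_p=\ZZ_p^\times\x_p+p^k\ZZ_p^7$ is the difference of the two lattices $\ZZ_p\x_p+p^k\ZZ_p^7$ and $p\ZZ_p\x_p+p^k\ZZ_p^7$.
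By \eqref{lattice} and inclusion--exclusion, the zeros $\x\in\ZZ^7$ lying in every $\Omega_p$ have weighted count
\[
\Bigl(\sigma_\infty(w)\prod_{p\in\mathcal{P}}\mu_p(\Omega_p)\prod_{p\notin\mathcal{P}}\mu_p(\ZZ_p^7)+o(1)\Bigr)B^4.
\]
Each of these $p$-adic sets is open and contains a nonsingular zero of $F$, so the constant is positive.
For large $B$, we obtain a point of $V(\QQ)$ close to $[\x_\infty]$ and congruent to $[\x_p]$ modulo $p^k$ for all $p\in\mathcal{P}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{values}]
The senary form $F=G(\x)-G(\y)$ is nonsingular.
By Cauchy--Schwarz and Theorem~\ref{six}, $G$ takes $\gg B^6/N_F(B)\gg B^{3-\eps}$ distinct values on $\ZZ^3\cap[-B,B]^3$.
These values are $O(B^3)$, and they are symmetric about $0$.
Take $B$ to be a small multiple of $X^{1/3}$.
\end{proof}

\begin{thebibliography}{BBGW26}

\bibitem[BBGW26]{BBGW26} D.~Bonolis, T.~Browning, J.~Glas, and V.~Y.~Wang, \emph{The Artin--Davenport conjecture on cubic forms}, arXiv:2610.08226.

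\bibitem[BV15]{BV15} T.~D.~Browning and P.~Vishe, \emph{Rational points on cubic hypersurfaces over $\FF_q(t)$}, Geom. Funct. Anal. \textbf{25} (2015), 671--732.

\bibitem[DFI93]{DFI93} W.~Duke, J.~Friedlander, and H.~Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. \textbf{112} (1993), 1--8.

\bibitem[HB83]{HB83} D.~R.~Heath-Brown, \emph{Cubic forms in ten variables}, Proc. London Math. Soc. (3) \textbf{47} (1983), 225--257.

\bibitem[HB96]{HB96} D.~R.~Heath-Brown, \emph{A new form of the circle method, and its application to quadratic forms}, J. Reine Angew. Math. \textbf{481} (1996), 149--206.

\bibitem[HB98]{HB98} D.~R.~Heath-Brown, \emph{The circle method and diagonal cubic forms}, Philos. Trans. Roy. Soc. London Ser. A \textbf{356} (1998), 673--699.

\bibitem[Hoo86]{Hoo86} C.~Hooley, \emph{On Waring's problem}, Acta Math. \textbf{157} (1986), 49--97.

\bibitem[Hoo88]{Hoo88} C.~Hooley, \emph{On nonary cubic forms}, J. Reine Angew. Math. \textbf{386} (1988), 32--98.

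\bibitem[Hoo97]{Hoo97} C.~Hooley, \emph{On Hypothesis $K^*$ in Waring's problem}, Sieve methods, exponential sums, and their applications in number theory, London Math. Soc. Lecture Note Ser. 237, 1997, pp.~175--185.

\bibitem[Hoo14]{Hoo14} C.~Hooley, \emph{On octonary cubic forms}, Proc. London Math. Soc. (3) \textbf{109} (2014), 241--281.

\bibitem[Igu00]{Igu00} J.~Igusa, \emph{An introduction to the theory of local zeta functions}, AMS/IP Stud. Adv. Math. 14, 2000.

\bibitem[Jut92]{Jut92} M.~Jutila, \emph{Transformations of exponential sums}, Proceedings of the Amalfi Conference on Analytic Number Theory, Univ. Salerno, 1992, pp.~263--270.

\bibitem[Kat99]{Kat99} N.~M.~Katz, \emph{Estimates for ``singular'' exponential sums}, Internat. Math. Res. Notices (1999), no.~16, 875--899.

\bibitem[RM19]{RM19} S.~L.~Rydin Myerson, \emph{Systems of cubic forms in many variables}, J. Reine Angew. Math. \textbf{757} (2019), 309--328.

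\bibitem[Sal23]{Sal23} P.~Salberger, \emph{Counting rational points on projective varieties}, Proc. London Math. Soc. (3) \textbf{126} (2023), 1092--1133.

\bibitem[Tit86]{Tit86} E.~C.~Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.

\bibitem[Wan21]{Wan21} V.~Y.~Wang, \emph{Sums of cubes and the Ratios Conjectures}, arXiv:2108.03398.

\bibitem[Wan23]{Wan23} V.~Y.~Wang, \emph{Dichotomous point counts over finite fields}, J. Number Theory \textbf{250} (2023), 1--34; arXiv:2202.10427.

\end{thebibliography}

\end{document}
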